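\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Lf}{\mathrm{L}}
\newcommand{\Rt}{\mathrm{R}}
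\newcommand{\T}{\mathsf{T}}

\title{Learning Mixtures of Markov Chains in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mixtures of Markov chains are a standard model for trajectories drawn from a population with unobserved types. Published efficient algorithms for them require the chains to be well separated, to mix quickly, or to satisfy rank conditions. This raises the question of whether an arbitrary mixture can be learned without exponential search. A known statistical query bound excludes polynomial time. We show that quasi-polynomial time suffices. Any mixture of $k$ Markov chains of length $p$ on $b$ states can be learned to total variation error $\varepsilon$ in time $\exp\{C\log^9(pbk/\varepsilon)\}$, with no condition on the weights or on the transition matrices, which may change with time. The method conditions on simulated data to obtain reference laws near the unknown components, and expands each component around them to polylogarithmic order. It also learns mixtures of graphical models on a known graph of bounded treewidth, and a class of hidden Markov models that may mix arbitrarily slowly.
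\end{abstract}

\section{Introduction}\label{sec_intro}

Sequences of discrete states are recorded in many fields, and a single Markov chain rarely describes a whole population. A common remedy gives each unit an unobserved type and each type its own chain. Flexible versions of this model have many types and transition probabilities that vary with time. This flexibility raises a basic computational question, because the likelihood is not concave and the number of possible trajectories is exponential in their length.

We consider a trajectory $X=(X_1,\dots,X_p)$ with states in $\{1,\dots,b\}$ and law
\begin{equation}\label{eq_model}
P(x)\;=\;\sum_{j=1}^k w_j\,\pi_j(x_1)\prod_{t=2}^p M_{j,t}(x_{t-1},x_t).
\end{equation}
The weights $w_j$, initial laws $\pi_j$ and transition matrices $M_{j,t}$ are unknown and arbitrary. Three familiar classes of models have this form.
\begin{enumerate}[leftmargin=0.6cm]
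\item \textbf{Heterogeneous dynamics.} The mover--stayer model and its extensions describe job mobility, credit ratings and web navigation \citep{blumen,frydman,cadez}.
\item \textbf{Latent decision processes.} A hidden context selects one of $k$ Markov decision processes \citep{kwon}. Under any Markov policy, the sequence of states, actions and rewards follows \eqref{eq_model}.
\item \textbf{Regime switching.} A hidden regime selects the transition matrix at each time \citep{hamilton}. Each possible regime path is then one component, so $k$ is very large.
\end{enumerate}

The parameters of \eqref{eq_model} need not be identifiable. Following \citet{kearns}, we therefore aim to learn the law itself in total variation. We ask
\begin{center}
(Q1) \ \emph{Can every mixture \eqref{eq_model} be learned in time polynomial in $p$, $b$ and $k$?}\\
(Q2) \ \emph{If not, can exponential time be avoided?}
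\end{center}

Published algorithms make the problem tractable by restricting the mixture. Spectral methods assume that certain matrices have full rank \citep{gupta,spaeh}. Clustering methods assume that the chains differ appreciably and that each trajectory is longer than the mixing time \citep{kausik,lee}. Without such conditions, the methods we know of either tabulate all $b^p$ trajectories or search a grid of parameters. Even when the coordinates are binary and independent given the type, the best published bound we know of is $(p/\varepsilon)^{O(k^2)}$, up to a factor depending on $k$ \citep{chenmoitra}.

The answer to (Q1) is negative for statistical query algorithms, by a known reduction from sparse parities. Our main result answers (Q2) in the affirmative. We construct an algorithm whose output $Q$ satisfies
\[
\EE\,\TV(P,Q)\le\varepsilon\qquad\text{in time}\qquad \exp\{C\log^9(pbk/\varepsilon)\}
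\]
for every mixture \eqref{eq_model}. To our knowledge, no published algorithm learns arbitrary mixtures of Markov chains in subexponential time. The exponent is polylogarithmic in $k$, so the theorem remains useful when $k$ is superpolynomial. We use this to learn regime-switching models whose hidden chain mixes arbitrarily slowly.

The starting point is an idea of \citet{cuixu}. They bound the identification ambiguity in a latent variable model by two moves. Conditioning on most of the responses replaces the latent variable by a computable proxy. The residual is then expanded to an order that grows logarithmically, with weights that track the size of each term. We turn these two moves into an algorithm. The main obstacle is that their responses are independent given the latent variable, while ours are not. A trajectory reveals only the transitions out of the states it visits, so one trajectory does not provide a proxy for its chain. Moreover, two chains can agree on half of their trajectories and be nearly singular on the rest, so an expansion of one around the other can only be valid locally. We address the first difficulty by conditioning on a branching family of simulated trajectories, and the second by damping the expansion.

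\subsection{Related Work}

\citet{batu} studied interleaved outputs of several chains. For independent trajectories of homogeneous chains, \citet{gupta} recovered the parameters from paths of length three under non-degeneracy conditions, which \citet{spaeh} relaxed. \citet{kausik} and \citet{lee} treat long trajectories under mixing and separation. Mixtures of graphical models have been identified under rank or separation conditions \citep{anandkumar,gordon}. These papers recover parameters or labels, which is a stronger conclusion than ours and is impossible in our generality.

A second literature learns mixtures in total variation without separation. For product distributions, \citet{fos} obtained exponent $O(k^3)$ and \citet{chenmoitra} reduced it to $O(k^2)$. Spherical Gaussian location mixtures can be learned in polynomial time, as shown by \citet{dk} for means in a small ball and by \citet{dodao} in general. Hidden Markov models can be learned under rank conditions \citep{hsu}, and are otherwise at least as hard as noisy parities \citep{mosselroch}. \citet{sharan} predict well on average from a short window, which is weaker than learning the joint law.

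Several of our tools have precedents. Piecewise low-degree approximation around warm starts appears in work on Gaussian mixtures \citep{gatmiry,cks}. \citet{bakshi} expand quantum states in a low-weight basis around a product state, and \citet{cgmv} study low-degree approximation under dependent laws. The fact that a latent variable of small entropy leaves little dependence after conditioning underlies the pinning lemma \citep{montanari,austin}. Our fitting step uses positive semidefinite density models \citep{rudi}, the optimality condition for likelihoods over convex classes \citep{lindsay,patilea}, and the Frank--Wolfe method \citep{hazan}. One tail bound follows the argument of \citet{khas}. The new ingredients are the damped expansion (Lemmas~\ref{lem_weight} and~\ref{lem_expand}), the branching construction of references (Lemma~\ref{lem_decode}), and the recursion that joins them. No theorem of \citet{cuixu} is used.

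\subsection{Notation}
Write $[b]=\{1,\dots,b\}$. Measures on finite sets are identified with their mass functions, and $|S|$ is the total mass of a measure $S$. The norm $\|\cdot\|$ is Euclidean. We set $\TV(P,Q)=\frac12\sum_x|P(x)-Q(x)|$ and $H(P,Q)=\|\sqrt P-\sqrt Q\|$. The letter $C$ denotes an absolute constant whose value can differ between occurrences. Throughout, $p,b,k\ge2$ and $\varepsilon\le1/2$.

\section{Problem Setup}\label{sec_setup}

Given its middle state, the two halves of a Markov chain are independent. This is the only property that we use, so we work with the class it defines.

Consider the perfect binary tree with $d$ levels and $2^d-1$ nodes. Let $\Omega_d$ be the set of assignments of a symbol in $[b]$ to each node, with $\Omega_0$ a single point. We write $x=(a,x_\Lf,x_\Rt)$, where $a$ is the symbol at the root and $x_\Lf,x_\Rt\in\Omega_{d-1}$. Let $\an(v)$ be the set of strict ancestors of a node $v$.

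\begin{definition}\label{def_hier}
A law $F$ on $\Omega_d$ is \textbf{hierarchical}, written $F\in\cH_d$, if
\[
F(x)=\prod_v f_v(x_v\mid x_{\an(v)})
\]
for some conditional probability tables $f_v$. Equivalently, $F(a,x_\Lf,x_\Rt)=f(a)F_{a,\Lf}(x_\Lf)F_{a,\Rt}(x_\Rt)$ with $F_{a,\Lf},F_{a,\Rt}\in\cH_{d-1}$.
\end{definition}

\begin{remark}\label{rem_paths}
Suppose $F$ is proportional to a product of nonnegative factors, each involving only nodes on one root-to-leaf path. Then $F\in\cH_d$. Indeed, fixing the root splits the factors between the two subtrees, and induction applies. Now number the nodes from left to right, so that the root is the middle time. Of any two consecutive nodes, one is an ancestor of the other. Hence every Markov chain of length $2^d-1$ is hierarchical. Other lengths are handled by appending a constant symbol.
\end{remark}

An algorithm receives independent draws from $P$ and returns a law $Q$, given as a procedure that samples from it. Time is the expected number of operations, counting real arithmetic, square roots, comparisons and random draws at unit cost. It bounds both the construction of $Q$ and each later draw from $Q$. We control $\EE\,\TV(P,Q)$. Replacing $\varepsilon$ by $\varepsilon\delta$ gives error at most $\varepsilon$ with probability $1-\delta$.

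\section{Main Results}\label{sec_main}

\subsection{Impossibility of Polynomial-Time Learning}

A statistical query algorithm sees $P$ only through expectations of functions with values in $[-1,1]$, each reported to within a tolerance $\tau$. The next bound is known \citep{blum,fos,chenmoitra}. We include it as the benchmark for our result.

\begin{proposition}[Query lower bound]\label{prop_sq}
Let $b=2$ and $m=\lfloor\log_2k\rfloor+1\le p$. Suppose a statistical query algorithm achieves $\TV(P,Q)<1/4$ with probability $2/3$ for every mixture \eqref{eq_model}. Then it makes at least $\tau^2\{\frac23\binom pm-1\}$ queries.
\end{proposition}

For $k=p$, either the number of queries or $1/\tau$ is at least $\exp(c\log^2p)$ for a constant $c>0$. Quasi-polynomial time is thus the natural target.

\subsection{Possibility of Quasi-Polynomial-Time Learning}

\begin{theorem}[Markov mixtures]\label{thm_markov}
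There is an algorithm that, given $p,b,k,\varepsilon$ and independent draws from any mixture \eqref{eq_model}, returns $Q$ with $\EE\,\TV(P,Q)\le\varepsilon$ in time $\exp\{C\log^9(pbk/\varepsilon)\}$.
\end{theorem}

The chains may be periodic, absorbing or deterministic, and different components may nearly coincide. The theorem follows from a result for hierarchical laws, which also tolerates a small arbitrary remainder.

\begin{assumption}\label{ass_mix}
The law $P$ on $\Omega_d$ has a representation $P=\sum_{j=1}^kw_jF_j+P^\circ$, where $w_j\ge0$, $F_j\in\cH_d$, and $P^\circ$ is a nonnegative measure of mass $\omega$.
\end{assumption}

\begin{theorem}[Hierarchical mixtures]\label{thm_hier}
Let $h\ge1$, $n=2^h$, $0<\eta\le1/(nbk)$ and $\ell=\log(1/\eta)$. There is an algorithm that, for every $P$ satisfying Assumption~\ref{ass_mix} with $d=h$, returns $Q$ with
\[
\EE\,H^2(P,Q)\;\le\; n^{16h}(\omega+\eta)
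\]
in time $\exp\{Ch^4\ell^2\log(nb)\}$. The law $Q$ is positive, and $Q(x)$ can be computed up to a constant factor that does not depend on $x$.
\end{theorem}

The following example shows the two difficulties caused by dependence.

\begin{example}\label{ex_lanes}
Let the state be a pair consisting of a lane and a bit. In lane 0, all components produce fair bits. In lane 1, each component produces bits with its own time-varying biases. If the lane is chosen by a fair coin and never changes, then half of the trajectories carry no information about their type, however long they are. Two components then agree on half of their mass and may be nearly singular on the other half. If the lane changes at an intermediate rate, each trajectory displays a different fragment of its chain.
\end{example}

\begin{remark}\label{rem_method}
The algorithm alternates between two descriptions of $P$. One is an accurate estimate $Q$. The other is a list of known hierarchical laws, called references, such that for most $x$ some reference $R$ has $R(x)\ge P(x)/\lambda$. The factor $\lambda$ is large, but $\log\lambda$ is polylogarithmic.

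To pass from a list to an estimate, we expand $\sqrt{F_j}$ in an orthonormal basis built from $R$. Let $\Lambda(x)$ be the sum, along $x$, of the Hellinger discrepancies between the tables of $F_j$ and $R$. The damped function $\sqrt{F_j}\,e^{-t\Lambda}$ has geometrically decaying coefficients, whatever $F_j$ is. A contour integral in $t$ removes the damping wherever $R$ is comparable to $F_j$. Hence $P$ is close to a convex family of quasi-polynomial dimension, which we fit by maximum likelihood.

To pass from an estimate to a list, we condition. For each symbol at the root, we simulate a left half from $Q$ and predict the right half given that simulation. We repeat this inside both halves. The simulated data stand in for the unknown type, and the predictions form a hierarchical law. A whole trajectory carries at most $\log k$ nats about the type, and each level of the tree spends this budget once.

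Finally, we work upward through the tree. Joining the lists for two subtrees squares $\lambda$. Fitting an estimate and extracting a new list restores the original value of $\lambda$, at the price of multiplying the error by a power of $n$. There are only $h=\log_2n$ levels, so this price is affordable.
\end{remark}

\subsection{Implications}

The first consequence covers chains of higher order and models on trees. A law \emph{factorizes over} a graph if it is proportional to a product of nonnegative functions of cliques.

\begin{corollary}[Bounded treewidth]\label{cor_tw}
Suppose we are given a graph on $p$ vertices and a tree decomposition of width $\tau\ge1$. Any mixture of $k$ laws on $[b]^p$ that factorize over this graph can be learned with $\EE\,\TV(P,Q)\le\varepsilon$ in time $\exp\{C\tau^3\log^9(pbk/\varepsilon)\}$.
\end{corollary}

The second consequence lets the type change along the trajectory. Let $Z_1,\dots,Z_p$ be a hidden Markov chain on $J\ge2$ regimes, with transition matrices $A_t$ from time $t$ to $t+1$. Given $Z$, let $X$ be a Markov chain whose law at time $t$, given $X_{t-1}$, depends only on $t$ and $Z_t$ and is otherwise arbitrary. This includes hidden Markov models with time-varying emissions.

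\begin{corollary}[Slowly switching regimes]\label{cor_hmm}
Suppose that for known $\rho>0$ and $\kappa\ge1$,
\[
A_t(i,j)\ge\rho\quad\text{and}\quad 1-A_t(i,i)\le\kappa\rho\qquad\text{for all }t,i,j.
\]
Then the law of $X$ can be learned with $\EE\,\TV(P,Q)\le\varepsilon$ in time $\exp\{C\kappa^2\log^{11}(pb\kappa/\varepsilon)\}$.
\end{corollary}

The bound does not depend on $\rho$. For example, it is quasi-polynomial for a fixed number of regimes with comparable switching rates, however small those rates are. Tabulating windows as long as the mixing time would instead cost $b^{\Omega(1/\rho)}$. No rank or observability condition is needed.

\section{Conclusion}

Arbitrary mixtures of Markov chains can be learned in quasi-polynomial time, so separation, mixing and rank conditions are not needed to avoid exponential search. The result is theoretical, and the algorithm is not practical as it stands.

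Three questions remain open. First, the power of the logarithm is 9 in Theorem~\ref{thm_markov} and 2 in Proposition~\ref{prop_sq}. Second, our output is not itself a mixture of chains, and our sample size is quasi-polynomial, although polynomially many samples suffice with unlimited computation. Third, Corollary~\ref{cor_tw} needs a known graph shared by all components, and our recursion does not cover unknown graphs.

\clearpage
\appendix

\section{Preliminaries}

For probability laws, $\TV\le H$ and $H^2\le2$, and neither distance increases under marginalization. We also apply $H$ to nonnegative measures.

We order the nodes of a tree in \emph{preorder}: a node, then its left subtree, then its right subtree. A \emph{prefix} is an assignment of symbols to an initial segment of this order. For a law $S$, we write $S(z)$ for the probability of a prefix $z$ and $S(\cdot\mid z)$ for the conditional law. Suppose $F\in\cH_d$ and $z$ assigns exactly the nodes that precede $v$. Then the conditional law of the subtree at $v$ depends on $z$ only through $z_{\an(v)}$. It is computed from the tables of $F$, and we use this as its definition when $F(z)=0$.

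\section{Proofs of Main Results}

\subsection{Proof of Proposition~\ref{prop_sq}}

For $S\subseteq[p]$ with $m$ elements, let $P_S$ be uniform on the binary strings with even sum over $S$. Fixing the bits in $S$ shows that $P_S$ is a mixture of $2^{m-1}\le k$ product laws, so it has the form \eqref{eq_model}. The mean of a query under $P_S$ differs from its uniform mean by its Fourier coefficient at $S$. By Parseval's identity, the difference exceeds $\tau$ in absolute value for at most $\tau^{-2}$ sets $S$.

Let the oracle return the uniform mean whenever this is allowed, and fix the random bits of the algorithm. After $q$ queries, the output is the same for all but $q/\tau^2$ sets. Distinct laws $P_S$ are at distance $1/2$, so this common output succeeds for at most one set. Averaging over $S$ gives $\frac23\binom pm\le q/\tau^2+1$. \qed

\subsection{Proof of Theorem~\ref{thm_hier}}

\medskip\noindent\underline{\it Step 0. Preliminaries.}
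The numbers $h,n,\eta,\ell$ are fixed throughout. We consider trees with $d\le h$ levels, which have fewer than $n$ nodes, and laws $P$ on $\Omega_d$ with a fixed representation as in Assumption~\ref{ass_mix}.

A \emph{reference} is a law $R\in\cH_d$ whose table entries $r_v(a\mid\alpha)$ are all at least $1/(nb)$. It is stored through its at most $nb^h$ entries. For a list $\cR=(R_1,\dots,R_K)$ of references, let $\bar R=K^{-1}\sum_cR_c$. For $\lambda\ge1$, say that $x$ is \emph{covered} for component $j$ if $w_jF_j(x)\le\lambda\max_cR_c(x)$. The \emph{uncovered mass} is
\[
U(\cR,\lambda)=\sum_{j=1}^k w_jF_j\{x:\ x\text{ is not covered for component }j\}.
\]

All of our estimates are \emph{tilted laws}, meaning that $Q\propto\bar Rg$ for some list and some computable function $g$ with $\eta\le g\le G$. For any prefix $z$, the law $\bar R(\cdot\mid z)$ is a mixture of the laws $R_c(\cdot\mid z)$ with computable weights. Drawing from it and accepting with probability $g/G$ gives an exact draw from $Q(\cdot\mid z)$, after at most $G/\eta$ trials in expectation.

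Step 1 expands a component around a reference. Step 2 turns a list into an estimate, Step 3 turns an estimate into a list, and Step 4 combines them.

\medskip\noindent\underline{\it Step 1. Expansion around a reference.}
Fix a reference $R$. For each node $v$ and each assignment $\alpha$ of its ancestors, choose an orthonormal basis $e^0_{v,\alpha},\dots,e^{b-1}_{v,\alpha}$ of $\RR^b$ with $e^0_{v,\alpha}=\sqrt{r_v(\cdot\mid\alpha)}$. For an array $y=(y_v)$ with entries in $\{0,\dots,b-1\}$, define
\[
\chi_y(x)=\prod_v e^{y_v}_{v,\,x_{\an(v)}}(x_v).
\]
Summing from the leaves upward shows that the $\chi_y$ form an orthonormal basis of $\RR^{\Omega_d}$. Let $|y|$ be the number of nonzero entries of $y$, and let $W_D(R)$ be the span of the $\chi_y$ with $|y|\le D$. We have
\begin{equation}\label{eq_basis}
\chi_0=\sqrt R,\qquad \chi_y^2\le(nb)^{|y|}R,\qquad \dim W_D(R)\le(nb)^D.
\end{equation}

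For $F\in\cH_d$ with tables $f_v$, put
\[
\delta_v(\alpha)=1-\sum_a\sqrt{f_v(a\mid\alpha)\,r_v(a\mid\alpha)}\in[0,1],\qquad \Lambda(x)=\sum_v\delta_v(x_{\an(v)}).
\]
Since $(1-\delta)e^\delta\le1$, summing from the leaves upward gives
\begin{equation}\label{eq_mart}
\sum_x\sqrt{F(x)R(x)}\,e^{\Lambda(x)}\le1.
\end{equation}

\begin{lemma}\label{lem_weight}
Let $\zeta=1+1/(8000h^2)$. For every $F\in\cH_d$ and every complex $t$ with $|t-1|\le1/2$,
\[
\sum_y\zeta^{|y|}\,\big|\langle\sqrt F e^{-t\Lambda},\chi_y\rangle\big|^2\le1.
\]
\end{lemma}
\begin{proof} See Appendix~\ref{app_weight}. \end{proof}

\begin{lemma}\label{lem_expand}
Let $0<\xi\le1/2$ and $D=\lceil Ch^2\log(1/\xi)\rceil$ with $C$ large enough. For every $F\in\cH_d$ there are $\theta:\Omega_d\to[0,1]$ and $u\in W_D(R)$ with
\[
\|u\|\le1,\qquad\|u-\theta\sqrt F\|^2\le\xi,\qquad\sum_x(1-\theta)\sqrt{FR}\le\xi.
\]
\end{lemma}
\begin{proof}
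Let $m=\lceil\log_2(1/\xi)\rceil$ and $\theta=e^{-\Lambda}\sum_{i=0}^m\Lambda^i/i!$. This is the probability that a Poisson variable with mean $\Lambda$ is at most $m$. Markov's inequality for the exponential moment with base 2 gives $1-\theta\le2^{-m}e^\Lambda$. The third bound now follows from \eqref{eq_mart}.

Let $u$ be the projection of $\theta\sqrt F$ onto $W_D(R)$, so that $\|u\|\le1$. Cauchy's formula gives
\[
\frac{\Lambda^ie^{-\Lambda}}{i!}\sqrt F=\frac1{2\pi\mathrm i}\oint_{|s|=1/2}\sqrt F\,e^{-(1-s)\Lambda}\,\frac{ds}{s^{i+1}}.
\]
By Lemma~\ref{lem_weight}, the part of $\sqrt Fe^{-(1-s)\Lambda}$ orthogonal to $W_D(R)$ has norm at most $\zeta^{-D/2}$. Summing over $i\le m$ gives $\|u-\theta\sqrt F\|\le2^{m+1}\zeta^{-D/2}$. This is at most $\sqrt\xi$ by the choice of $D$.
\end{proof}

\medskip\noindent\underline{\it Step 2. From a list to an estimate.}

\begin{lemma}\label{lem_fit}
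Given a list $\cR$ of $K$ references, a number $\lambda\ge1$ and draws from $P$, one can compute a tilted law $Q$ with
\[
\EE\,H^2(P,Q)\le100\{U(\cR,\lambda)+\omega+\eta\}.
\]
The time, the sample size, the bound $G$ and the cost of evaluating $g$ are all at most $\exp\{Ch^2\log(nb)\log(kK\lambda/\eta)\}$.
\end{lemma}

\begin{proof}
\emph{The model.} Let $\xi=\eta/(kK\sqrt\lambda)$ and take $D$ from Lemma~\ref{lem_expand}. Partition $\Omega_d$ into cells $B_c$, where $c$ is the first index that maximizes $R_c(x)$. Let $\chi_{c,y}$ be the basis built from $R_c$. Define a feature vector $\psi(x)$, of dimension $M\le K(nb)^D$, by
\[
\psi_{c,y}(x)=1\{x\in B_c\}\,\chi_{c,y}(x)\big/\sqrt{\bar R(x)},\qquad c\in[K],\ |y|\le D.
\]
By \eqref{eq_basis}, $\|\psi(x)\|^2\le K(nb)^{2D}$. Let $\cA$ be the set of positive semidefinite $M\times M$ matrices with trace at most $K$. For $A\in\cA$, set
\[
g_A=\eta+\psi^\T A\psi,\qquad Q_A=\bar R\,g_A.
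\]
Then $\eta\le g_A\le G:=1+K^2(nb)^{2D}$.

\emph{Approximation.} Apply Lemma~\ref{lem_expand} to each pair $(F_j,R_c)$ to obtain $\theta_{jc}$ and $u_{jc}$. Put $u_j=\sum_c1_{B_c}u_{jc}$. Then $u_j=\sqrt{\bar R}\,\psi^\T\beta_j$ for a vector $\beta_j$ with $\|\beta_j\|^2\le K$. If $x\in B_c$ is covered for component $j$, then $w_jF_j(x)\le\sqrt{\lambda F_j(x)R_c(x)}$. Therefore, with $U=U(\cR,\lambda)$,
\begin{align*}
\sum_jw_j\|u_j-\sqrt{F_j}\|^2
&\le2\sum_{j,c}w_j\|u_{jc}-\theta_{jc}\sqrt{F_j}\|^2+2\sum_{j,c}\sum_{x\in B_c}(1-\theta_{jc})^2w_jF_j\\
&\le2K\xi+2U+2kK\sqrt\lambda\,\xi\;\le\;2U+4\eta.
\end{align*}
The matrix $A^*=\sum_jw_j\beta_j\beta_j^\T$ lies in $\cA$, and $Q^*:=Q_{A^*}=\eta\bar R+\sum_jw_ju_j^2$. At each $x$, the numbers $\sqrt P$ and $\sqrt{Q^*}$ are the Euclidean norms of the vectors $(\sqrt{P^\circ},(\sqrt{w_jF_j})_j)$ and $(\sqrt{\eta\bar R},(\sqrt{w_j}\,u_j)_j)$. The reverse triangle inequality gives
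\begin{equation}\label{eq_approx}
H^2(P,Q^*)\le\omega+2U+5\eta.
\end{equation}

\emph{Fitting.} The function $\cL(A)=\EE_P\log g_A-\EE_{\bar R}\,g_A$ is concave. Appendix~\ref{app_fw} shows how to compute $\hat A\in\cA$, in time polynomial in $M$, $G$ and $1/\eta$, such that with probability at least $1-\eta$,
\begin{equation}\label{eq_foc}
\langle\nabla\cL(\hat A),A-\hat A\rangle\le\eta\qquad\text{for all }A\in\cA.
\end{equation}
Write $\hat Q=Q_{\hat A}$. Taking $A=A^*$ in \eqref{eq_foc} gives $\sum_xPQ^*/\hat Q+|\hat Q|\le1+|Q^*|+\eta$. With $S=\sqrt{PQ^*}$, it follows that
\[
H^2(S,\hat Q)\le\sum_x\frac{(S-\hat Q)^2}{\hat Q}\le1+|Q^*|-2|S|+\eta=H^2(P,Q^*)+\eta.
\]
Since $S$ lies between $P$ and $Q^*$ at every point, $H(P,S)\le H(P,Q^*)$. Hence $H(P,\hat Q)\le2\{H^2(P,Q^*)+\eta\}^{1/2}$.

Let $Q=\hat Q/|\hat Q|$. Then $H(Q,\hat Q)=\big|1-|\hat Q|^{1/2}\big|\le H(P,\hat Q)$. By \eqref{eq_approx}, $H^2(P,Q)\le16(\omega+2U+6\eta)$. The failure of \eqref{eq_foc} adds at most $2\eta$ to the expectation.
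\end{proof}

\medskip\noindent\underline{\it Step 3. From an estimate to a list.}
The next lemma uses no data. Its constants $K_*$ and $\lambda_*$ do not depend on the list from which $Q$ was built, which is what keeps the recursion from growing.

\begin{lemma}\label{lem_decode}
There are $K_*,\lambda_*\le\exp(Ch^2\ell^2)$, depending only on $h$ and $\eta$, with the following property. From any tilted law $Q$ one can generate a list $\cR$ of $K_*$ references with
\[
\EE\,U(\cR,\lambda_*)\le4n^3H^2(P,Q)+11\eta.
\]
The time is polynomial in $K_*$, $(2b)^h$ and the cost of drawing from $Q$ given a prefix.
\end{lemma}

\begin{proof}
\emph{Construction.} For each node $v$ and each assignment $\alpha$ of its ancestors, we build a prefix $z(v,\alpha)$. It assigns exactly the nodes preceding $v$ and agrees with $\alpha$. The prefix of the root is empty. Suppose $v$ has children $v_\Lf,v_\Rt$ and $z=z(v,\alpha)$ has been built. For each $a\in[b]$, independently draw an assignment $Y_{v,\alpha,a}$ of the subtree at $v_\Lf$ from $Q(\cdot\mid z,a)$. Then set
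\[
z(v_\Lf,\alpha a)=(z,a),\qquad z(v_\Rt,\alpha a)=(z,a,Y_{v,\alpha,a}).
\]
The tables $r_v(a\mid\alpha)=Q\{x_v=a\mid z(v,\alpha)\}$ define a random law $R\in\cH_d$. We perform $K_*$ independent runs of this construction.

The tables are not available exactly. We estimate each by empirical frequencies $\tilde r$, using separate draws. By Hoeffding's inequality, with probability $1-\eta$ all entries in all runs are accurate to within $1/(nb)$. We output the tables
\[
\hat r=\frac{\tilde r+2/(nb)}{1+2/n}.
\]
They always define a reference $\hat R$. When the estimates are accurate, $\hat r\ge r/(1+2/n)$, and so $\hat R\ge e^{-2}R$.

\emph{An auxiliary law.} Fix $x\in\Omega_d$. The value $R(x)$ depends only on the draws $Y_v:=Y_{v,x_{\an(v)},x_v}$, where $Y_v$ is empty if $v$ is a leaf. Write $Y=(Y_v)$, $z_v=z(v,x_{\an(v)})$ and $R_Y(x)=R(x)$. For a law $S$ on $\Omega_d$, define
\[
S_x(Y)=\prod_vS(Y_v\mid z_v,x_v),\qquad S[x,Y]=\prod_vS(x_v,Y_v\mid z_v).
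\]
In one run, $Y$ has law $Q_x$. For a component $F$, the conditional laws depend only on the ancestors. Thus
\[
Q[x,Y]=R_Y(x)\,Q_x(Y),\qquad F[x,Y]=F(x)\,F_x(Y).
\]
Under the law $F[\cdot]$, induction from the root shows that each of the prefixes $z_v$ and $(z_v,x_v,Y_v)$ is distributed as the prefix of the same length under $F$.

Fix a component $F=F_j$ with $w_j\ge\eta/k$. The other components have total weight at most $\eta$. We bound four events under $F[\cdot]$.

(i) Appendix~\ref{app_tail} proves that, for some $T\le Ch^2\ell^2$ depending only on $h$ and $\eta$,
\begin{equation}\label{eq_tail}
F[x,Y]\le e^TP[x,Y]\quad\text{except with probability }2\eta.
\end{equation}

(ii) Call a prefix $z$ with $P(z)>0$ \emph{bad} if $|\sqrt{Q(z)/P(z)}-1|>1/n$. For each length, the bad prefixes have $P$-probability at most $n^2H^2(P,Q)$. Let $q_j$ be the probability that some $z_v$ or $(z_v,x_v,Y_v)$ is bad. There are fewer than $2n$ such prefixes and $\sum_jw_jF_j\le P$, so
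\[
\sum_jw_jq_j\le2n^3H^2(P,Q).
\]
If none is bad, each factor of $Q[x,Y]$ is at least $\{(n-1)/(n+1)\}^2\ge e^{-6/n}$ times the corresponding factor of $P[x,Y]$. Then $Q[x,Y]\ge e^{-6}P[x,Y]$.

(iii) The function $F(x)Q_x(Y)$ sums to one over $(x,Y)$. Hence $F_x(Y)\ge\eta Q_x(Y)$ except with probability $\eta$.

(iv) The function $R_Y(x)F_x(Y)$ also sums to one, since it is the law of a process that draws each $x_v$ from $Q$ and each $Y_v$ from $F$. Hence $F(x)\ge\eta R_Y(x)$ except with probability $\eta$.

\emph{Covering.} Put $\lambda_0=e^{T+6}/\eta$, and call $(x,Y)$ \emph{good} if
\[
F(x)\le\lambda_0R_Y(x)\qquad\text{and}\qquad F_x(Y)\le\lambda_0Q_x(Y).
\]
By (i)--(iv), the pair is good except with $F[\cdot]$-probability $4\eta+q_j$. So, outside a set of $x$ with $F$-probability at most $8\eta+2q_j$, the good $Y$ have $F_x$-probability at least $1/2$. Their $Q_x$-probability is then at least $1/(2\lambda_0)$.

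Take $K_*=\lceil2\lambda_0\ell\rceil$ and $\lambda_*=e^2\lambda_0$. For each such $x$, some run has $F(x)\le\lambda_0R(x)$ except with probability $\eta$. If the tables were estimated accurately, $x$ is then covered. Multiplying by $w_j$, summing, and adding the light components gives
\[
\EE\,U(\cR,\lambda_*)\le(8\eta+\eta+\eta)+2\sum_jw_jq_j+\eta\le4n^3H^2(P,Q)+11\eta.\qedhere
\]
\end{proof}

\medskip\noindent\underline{\it Step 4. The recursion.}
We construct, for $d=0,\dots,h$, an algorithm that uses at most $s_d$ draws and achieves $\EE\,H^2(P,Q)\le c_d(\omega+\eta)$ for every $P$ on $\Omega_d$ satisfying Assumption~\ref{ass_mix}. For $d=0$ there is nothing to learn, and we take $c_0=0$ and $s_0=1$.

Let $d\ge1$. For a root symbol $a$ with $P(a)>0$ and a side $\sigma\in\{\Lf,\Rt\}$, let $P_{a,\sigma}$ be the conditional law of $x_\sigma$ given $a$. It satisfies Assumption~\ref{ass_mix} with components $F_{j,a,\sigma}$, weights $w_{j|a}=w_jf_j(a)/P(a)$, and remainder of mass $\omega_a=P^\circ(a)/P(a)$. Note that $\sum_aP(a)\omega_a=\omega$. The algorithm has three stages.
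\begin{enumerate}[leftmargin=0.7cm]
\item Take $\lceil8b\ell s_{d-1}/\eta\rceil$ draws and group them by root symbol. For each $a$ that occurs at least $s_{d-1}$ times and each $\sigma$, run the algorithm of depth $d-1$ on $P_{a,\sigma}$. Apply Lemma~\ref{lem_decode} to its output to get a list $(R^{a,\sigma}_c)_{c\le K_*}$. For the other symbols use $K_*$ copies of the uniform law.
\item Form the list $\cR$ of the $K_*^2$ references
\[
R_{c,c'}(a,x_\Lf,x_\Rt)=b^{-1}R^{a,\Lf}_c(x_\Lf)\,R^{a,\Rt}_{c'}(x_\Rt).
\]
\item Apply Lemma~\ref{lem_fit} to $\cR$ with $\lambda=\lambda_*^2bk/\eta$, using fresh draws.
\end{enumerate}

Suppose $w_{j|a}\ge\eta/k$, and that $x_\Lf$ and $x_\Rt$ are both covered for component $j$ by their lists. Then
\[
w_jF_j(x)=\frac{P(a)}{w_{j|a}}\,\{w_{j|a}F_{j,a,\Lf}(x_\Lf)\}\{w_{j|a}F_{j,a,\Rt}(x_\Rt)\}\le\lambda\max_{c,c'}R_{c,c'}(x),
\]
so $x$ is covered. The pairs $(j,a)$ with $w_{j|a}<\eta/k$ carry mass at most $\eta$, and so do the symbols with $P(a)<\eta/b$. By Chernoff's inequality, each remaining symbol occurs at least $s_{d-1}$ times except with probability $\eta$. Given the root symbols, the draws passed to a recursive call are independent with the correct law. Lemma~\ref{lem_decode} therefore yields
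\[
\EE\,U(\cR,\lambda)\le3\eta+2\sum_aP(a)\{4n^3c_{d-1}(\omega_a+\eta)+11\eta\}=8n^3c_{d-1}(\omega+\eta)+25\eta.
\]
By Lemma~\ref{lem_fit} we may take $c_d=2600(n^3c_{d-1}+1)$. Since $n\ge2$, this gives $c_h\le(5200n^3)^h\le n^{16h}$.

It remains to bound the time. In every call, $\log(kK_*^2\lambda/\eta)\le Ch^2\ell^2$. Each use of Lemma~\ref{lem_fit} or Lemma~\ref{lem_decode} thus costs at most $\exp\{Ch^4\ell^2\log(nb)\}$. There are at most $(2b)^{h+1}$ calls. Grouping by root symbol multiplies the sample size by at most $(9b\ell/\eta)^h\le e^{Ch\ell}$ over all levels. Both factors are absorbed into the constant. \qed

\subsection{Proofs of Theorem~\ref{thm_markov} and Corollary~\ref{cor_tw}}

For Theorem~\ref{thm_markov}, let $h=\lceil\log_2(p+1)\rceil$ and pad each trajectory to length $2^h-1$. By Remark~\ref{rem_paths}, Assumption~\ref{ass_mix} holds with $\omega=0$. Apply Theorem~\ref{thm_hier} with
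\begin{equation}\label{eq_eta}
\eta=\frac{\varepsilon^2}{2n^{16h}bk},
\end{equation}
and delete the padding from the output. Then $\EE\,\TV\le(\EE H^2)^{1/2}\le\varepsilon$. With $N=pbk/\varepsilon$, we have $h\le C\log N$ and $\ell\le C\log^2N$, which gives the time bound. The choice \eqref{eq_eta} achieves the same accuracy whenever $\omega\le\varepsilon^2/(2n^{16h})$.

For Corollary~\ref{cor_tw} we use the following result of \citet{bh}. A tree decomposition of width $\tau$ of a graph on $p$ vertices can be converted in polynomial time into a rooted binary one of width at most $3\tau+2$ and depth $O(\log p)$. Complete the tree to a perfect one using empty bags. Assign each vertex to the highest bag containing it, and encode the variables assigned to a bag as one symbol from an alphabet of size $b^{3\tau+3}$.

Each clique lies in some bag, so its vertices are assigned to nodes on one root-to-leaf path. By Remark~\ref{rem_paths}, every component is hierarchical. Apply Theorem~\ref{thm_hier} and \eqref{eq_eta} with the enlarged alphabet. Now $h\le C\log N$, $\ell\le C\tau\log^2N$ and $\log(nb^{3\tau+3})\le C\tau\log N$. \qed

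\subsection{Proof of Corollary~\ref{cor_hmm}}

Let $m=\lceil\rho^{-1}\log(2p/\varepsilon)\rceil$. For $t\in[p]$, put $s=\max(1,t-m)$ and $V=(X_s,\dots,X_{t-1})$.

\emph{The distant past is negligible.} We use a backward contraction familiar from filter stability \citep{bcl}. Suppose $s>1$, and let $\nu_u$ be the law of $Z_u$ given $X_s,\dots,X_u$. Given $V$, the sequence $Z_t,Z_{t-1},\dots,Z_s$ is a Markov chain with
\[
\Pr(Z_u=i\mid Z_{u+1}=j,V)=\frac{\nu_u(i)A_u(i,j)}{\sum_{i'}\nu_u(i')A_u(i',j)}\ge\rho\,\nu_u(i).
\]
Each step contracts total variation by a factor $1-\rho$. So, given $V$, the law of $(Z_s,Z_t)$ is within $(1-\rho)^m$ of the product of its marginals. Given $V$, the sequence $X_{<s},Z_s,Z_t,X_t$ is also Markov, so the same bound holds for $(X_{<s},X_t)$. Equivalently,
\begin{equation}\label{eq_forget}
\EE\,\TV\{P(X_t\in\cdot\mid X_{<t}),\,P(X_t\in\cdot\mid V)\}\le(1-\rho)^m\le\varepsilon/(2p).
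\end{equation}
If $s=1$, the left side is zero.

\emph{Each window is nearly a finite mixture.} Given the path $Z_s,\dots,Z_t$, the window $(V,X_t)$ is a Markov chain. The number $I$ of switches in this path satisfies $\EE\,2^I\le(1+\kappa\rho)^m\le e^{\kappa\{\log(2p/\varepsilon)+1\}}$.

Take $h$ and $n$ as in the proof of Theorem~\ref{thm_markov}. Put $\varepsilon'=\varepsilon/(4p)$ and $N=pb\kappa/\varepsilon$. For $i_0=\lceil C\kappa\log^2N\rceil$, Markov's inequality gives $\Pr(I>i_0)\le\varepsilon'^2/(2n^{16h})$. There are at most $k=J(pJ)^{i_0}$ paths with at most $i_0$ switches. The hypotheses force $J\le\kappa+1$, so $\log k\le C\kappa\log^3N$.

We treat the other paths as the remainder $P^\circ$. By Theorem~\ref{thm_hier} and \eqref{eq_eta}, we obtain an estimate $Q_t$ of the padded window law with expected error at most $\varepsilon'$, in time $\exp(C\kappa^2\log^{11}N)$.

\emph{Joining the windows.} Let $q_t(\cdot\mid V)$ be the conditional law of $X_t$ under $Q_t$, given $V$ and the padding. It can be computed exactly, because $Q_t$ is known up to a constant. Output $Q=\prod_tq_t$. Under $P$, the mean total variation distance between $P(X_t\in\cdot\mid V)$ and $q_t(\cdot\mid V)$ is at most twice the error of $Q_t$. Coupling $P$ and $Q$ one time step after another and using \eqref{eq_forget} gives $\EE\,\TV(P,Q)\le p\{\varepsilon/(2p)+2\varepsilon'\}=\varepsilon$. \qed

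\section{Proofs of Technical Lemmas}

\subsection{Proof of Lemma~\ref{lem_weight}}\label{app_weight}

Let $\wt(y)$ be the number of nodes $v$ such that $y$ is nonzero somewhere in the subtree at $v$. Then $|y|\le\wt(y)$. For $y=(i,y_\Lf,y_\Rt)\ne0$, we have $\wt(y)=1+\wt(y_\Lf)+\wt(y_\Rt)$. Write $\phi=\sqrt Fe^{-t\Lambda}$ and
\[
\Gamma=\langle\phi,\chi_0\rangle,\qquad\epsilon=|1-\Gamma|,\qquad\cN=\sum_y\zeta^{\wt(y)}|\langle\phi,\chi_y\rangle|^2.
\]
Since $\|\phi\|\le1$, we have $|\Gamma|\le1$ and $\epsilon\le2$. We prove by induction on $d\le h$ that
\begin{equation}\label{eq_ind}
\cN\le\exp(-\mu_d\,\epsilon),\qquad\mu_d=\frac{(1+3/h)^{-d}}{16h}.
\end{equation}
This implies the lemma. For $d=0$, we have $\Gamma=\cN=1$.

Let $d\ge1$ and $\mu=\mu_{d-1}$. Write $f$, $r$ and $\delta$ for the two tables and their discrepancy at the root. Subscripts $(a,\Lf)$ and $(a,\Rt)$ refer to the two subtrees given the root symbol $a$. Put
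\[
\Gamma_a=\Gamma_{a,\Lf}\Gamma_{a,\Rt},\qquad\epsilon_a=|1-\Gamma_a|\le2,\qquad\bar\epsilon=\sum_af(a)\epsilon_a.
\]
The coefficient of $\phi$ at $y=(i,y_\Lf,y_\Rt)$ equals
\[
e^{-t\delta}\sum_ae^i(a)\sqrt{f(a)}\,\langle\phi_{a,\Lf},\chi^{a,\Lf}_{y_\Lf}\rangle\langle\phi_{a,\Rt},\chi^{a,\Rt}_{y_\Rt}\rangle.
\]
In particular, $\Gamma=e^{-t\delta}\sum_a\sqrt{f(a)r(a)}\,\Gamma_a$. Parseval's identity in the index $i$, with a correction for $y=0$, gives
\begin{equation}\label{eq_rec}
\cN=\zeta\,\Sigma-(\zeta-1)|\Gamma|^2,\qquad\Sigma=e^{-2\delta\operatorname{Re}t}\sum_af(a)\,\cN_{a,\Lf}\,\cN_{a,\Rt}.
\end{equation}

We first bound $\Sigma$. Since $\epsilon_a\le\epsilon_{a,\Lf}+\epsilon_{a,\Rt}$, the induction hypothesis gives
\[
\cN_{a,\Lf}\,\cN_{a,\Rt}\le e^{-\mu\epsilon_a}\le1-\mu(1-\mu)\epsilon_a.
\]
Also $e^{-2\delta\operatorname{Re}t}\le e^{-\delta}\le1-\delta/2$ and $\mu\bar\epsilon\le1/8$. Hence
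\begin{equation}\label{eq_sigma}
\Sigma\le1-\mu(1-\mu)\bar\epsilon-\delta/4.
\end{equation}

We next bound $\epsilon$. We have $|1-e^{-t\delta}|\le3\delta/2$ and $\sum_a\sqrt{fr}=1-\delta$, so $\epsilon\le5\delta/2+\sum_a\sqrt{fr}\,\epsilon_a$. By the inequality of arithmetic and geometric means,
\[
\sqrt{fr}\le f+\sqrt f\,|\sqrt r-\sqrt f|\le(1+1/h)f+(h/4)(\sqrt r-\sqrt f)^2.
\]
Using $\sum_a(\sqrt r-\sqrt f)^2=2\delta$ and $\epsilon_a\le2$, we obtain
\begin{equation}\label{eq_eps}
\epsilon\le(1+1/h)\bar\epsilon+4h\delta.
\end{equation}

Since $4h\mu\le1/4$, the bounds \eqref{eq_sigma} and \eqref{eq_eps} imply
\[
\Sigma\le1-\frac{\mu(1-\mu)}{1+1/h}\,\epsilon\le1-\frac{\mu\,\epsilon}{1+2/h}.
\]
In particular $\Sigma\le1$, so $\Sigma-|\Gamma|^2\le2(1-|\Gamma|)\le2\epsilon$. By \eqref{eq_rec},
\[
\cN\le1-\Big\{\frac{\mu}{1+2/h}-2(\zeta-1)\Big\}\epsilon.
\]
Finally, $\mu\ge e^{-3}/(16h)$, and so
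\[
\frac\mu{1+2/h}-\mu_d\ge\frac{\mu}{12h}\ge\frac1{4000h^2}=2(\zeta-1).
\]
Thus $\cN\le1-\mu_d\epsilon$, which proves \eqref{eq_ind}. \qed

\subsection{Proof of the Optimization Bound \eqref{eq_foc}}\label{app_fw}

The gradient is $\nabla\cL(A)=\EE_P(\psi\psi^\T/g_A)-\EE_{\bar R}(\psi\psi^\T)$. The entries of both random matrices are bounded by $G/\eta$. Start from $A=0$. At each iterate, estimate the gradient to within $\eta/(16K)$ in operator norm, using fresh draws from $P$ and $\bar R$. Two elements of $\cA$ differ by at most $2K$ in trace norm. Hence every derivative $\langle\nabla\cL(A),A'-A\rangle$ with $A'\in\cA$ is known to within $\eta/8$.

A linear function on $\cA$ is maximized at $0$ or at $K\beta\beta^\T$, where $\beta$ is a leading unit eigenvector. So we can find $A'$ that maximizes the estimated derivative to within $\eta/8$. If the estimated derivative toward $A'$ is at most $\eta/2$, we stop, and \eqref{eq_foc} holds.

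Otherwise the true derivative is at least $\eta/4$. Along the segment from $A$ to $A'$, the second derivative of $\cL$ is at least $-(G/\eta)^2$. Moving a fraction $\eta^3/(4G^2)$ of the way therefore raises $\cL$ by at least $\eta^4/(32G^2)$. The range of $\cL$ on $\cA$ has length at most $G+\log(G/\eta)$, so the number of iterations is polynomial in $G/\eta$. We halt at this number in any case. By Hoeffding's inequality and a union bound, polynomially many draws per iteration make all the estimates accurate with probability $1-\eta$. \qed

\subsection{Proof of the Tail Bound \eqref{eq_tail}}\label{app_tail}

Write $w=w_j\ge\eta/k\ge\eta^2$. All probabilities are under $F[\cdot]$. For a prefix $z$ with $F(z)>0$, let
\[
u(z)=\log\frac{P(z)}{wF(z)}\ge0.
\]
Reveal the pairs $(x_v,Y_v)$ one node at a time, in preorder. The step at $v$ has increment
\[
\Delta_v=\log\frac{F(x_v,Y_v\mid z_v)}{P(x_v,Y_v\mid z_v)}=u(z_v)-u(z_v,x_v,Y_v)\le u(z_v).
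\]
Let $W_i$ be the sum of the first $i$ increments. The final value $W_{\rm end}$ equals $\log(F[x,Y]/P[x,Y])$. Given the past, $\Delta_v$ has nonnegative mean and $e^{-\Delta_v}$ has mean at most one. Thus $W_i$ is a submartingale and $e^{-W_i}$ is a supermartingale.

\emph{The expected sum over a subtree.} Let $\KL_v(z)$ be the Kullback--Leibler divergence of the law of the subtree at $v$ under $F(\cdot\mid z)$ from its law under $P(\cdot\mid z)$. It is the expected decrease of $u$ when that subtree is appended to $z$, so $\KL_v(z)\le u(z)$. Let $E_v(z)$ be the expected sum of the increments in the subtree at $v$, given $z_v=z$. We claim that if this subtree has $i$ levels, then
\begin{equation}\label{eq_levels}
E_v(z)\le i\,\KL_v(z)\le h\,u(z).
\end{equation}
For a leaf, $E_v=\KL_v$. Otherwise, let $\kappa_0$ be the divergence for the symbol at $v$. Let $\kappa_\Lf$ and $\kappa_\Rt$ be the conditional means of $\KL_{v_\Lf}(z_{v_\Lf})$ and $\KL_{v_\Rt}(z_{v_\Rt})$. The chain rule shows that $\KL_v(z)=\kappa_0+\kappa_\Lf+\kappa_\Rt$ and that $\Delta_v$ has conditional mean $\kappa_0+\kappa_\Lf$. By induction,
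\[
E_v(z)\le\kappa_0+\kappa_\Lf+(i-1)(\kappa_\Lf+\kappa_\Rt)\le i\,\KL_v(z).
\]

\emph{The expected remaining sum.} At any time, the unrevealed nodes form at most $h$ complete subtrees, and the prefixes $z_v$ at their roots are already determined. Put $L=4\ell$. Let $\tau$ be the first time at which one of these prefixes has $u(z_v)>L$. Since $\EE\,e^{u(z_v)}\le1/w$ for every $v$,
\[
\Pr(\tau<\infty)\le ne^{-L}/w\le n\eta^2\le\eta.
\]
At any time before $\tau$, the next increment is at most $L$. By \eqref{eq_levels}, the conditional mean of the sum of all remaining increments is at most $h^2L$.

\emph{Iteration.} Let $\sigma\le\sigma'$ be stopping times bounded by the final time, and condition on the past at $\sigma$, on the event $\sigma<\tau$. By the submartingale property, $W_{\sigma'}-W_\sigma$ has mean at most $h^2L$. Its negative part is bounded by $e^{-(W_{\sigma'}-W_\sigma)}$, which has mean at most one. Its positive part therefore has mean at most $h^2L+1$. Put $B=3(h^2L+1)$. By Markov's inequality, the conditional probability that $W$ ever reaches $W_\sigma+B$ is at most $1/3$.

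Let $\sigma_0=0$, and let $\sigma_{i+1}$ be the first time after $\sigma_i$ at which $W\ge W_{\sigma_i}+B$. Put $m=\lceil\ell\rceil$ and $T=m(B+L)\le Ch^2\ell^2$. On the event $\tau=\infty$, each of these passages raises $W$ by at most $B+L$. So $W_{\rm end}>T$ requires $m$ successive passages, each starting before $\tau$. Consequently,
\[
\Pr(W_{\rm end}>T)\le\Pr(\tau<\infty)+3^{-m}\le2\eta,
\]
which is \eqref{eq_tail}. \qed

\end{document}
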